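\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}

\newcommand{\ep}{\varepsilon}
\newcommand{\re}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{thmbibl}{Theorem}
\renewcommand{\thethmbibl}{\Alph{thmbibl}}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\title{Optimal regularity of every order for roots of polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how smooth the roots of a monic complex polynomial of degree $d$ are when its coefficients are of class $C^{s}$, for every real $s>1$ and any number of parameters. At almost every point the roots have a Taylor expansion of order $s/d$, and the constant in the remainder belongs to weak $L^{d/(s-1)}$. Both exponents are optimal. The result extends to coefficients in Sobolev spaces, and to every H\"older continuous semialgebraic or subanalytic function of a smooth map.

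As consequences we obtain the exact Besov regularity of the roots, sharp bounds for their higher derivatives and for their variation, and the sharp modulus of continuity of the map from coefficients to roots.

\medskip
\noindent{\bf Mathematics Subject Classification 2020:} 26C10, 46E35, 14P10, 03C64.
\end{abstract}

\section{Introduction}

Let $d\geq 2$ be an integer, let $g:[0,1]\to\re$ be of class $C^{d-1,1}$, and let $f$ be a continuous function with $|f|^{d}=|g|$. Then $f$ is absolutely continuous, and
\begin{equation}\label{gg}
\mathrm{meas}\{t:|f'(t)|>M\}\leq C M^{-d/(d-1)}\qquad\forall M>0.
\end{equation}
M.~Ghisi and M.~Gobbino~\cite{GG} deduced this estimate from a higher order Glaeser inequality. It says that, however the zeroes of $g$ accumulate, $f'$ is distributed no worse than the derivative of $t^{1/d}$.

Our main question is whether the comparison with $t^{1/d}$ remains true at every order of smoothness, and for the roots of an arbitrary polynomial
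\begin{equation}\label{pol}
P(x,Z)=Z^{d}+a_{1}(x)Z^{d-1}+\ldots+a_{d}(x),\qquad x\in[0,1]^{n},
\end{equation}
with complex coefficients. The answer is positive. If the coefficients are of class $C^{s}$ with $s>1$, and $\lambda$ is a continuous root, then for almost every $x$ there is a polynomial $q_{x}$ such that
\begin{equation}\label{intro}
|\lambda(y)-q_{x}(y)|\leq G(x)\,|y-x|^{s/d}\quad\forall y,
\qquad
\mathrm{meas}\{G>M\}\leq CM^{-d/(s-1)}.
\end{equation}
For $t^{1/d}$ the best function $G$ is of the order of $t^{(1-s)/d}$, and so it saturates the second inequality. When monodromy prevents the choice of a continuous root, the same estimate holds for the unordered $d$-tuple of all roots (Theorem~\ref{thm:roots}).

Thus the roots have $s/d$ derivatives, and not just one. With $C^{d,1}$ coefficients, $\nabla\lambda$ has $1/d$ further derivatives in $L^{1}$, in the Besov sense. With $C^{\infty}$ coefficients, the approximate derivatives of order $j$ lie in weak $L^{d/(jd-1)}$ for every $j$. For $s<d$ the root curves need not be rectifiable, but they have finite $d/s$-variation. The estimates of high order also answer a question about first derivatives: they give the sharp rate at which the roots converge in $W^{1,q}$ when the coefficients converge (Corollary~\ref{cor:stab}).

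A second question is which property of roots is responsible for (\ref{intro}). It turns out that we only need them to be H\"older continuous semialgebraic functions of the coefficients. If $F$ is any $\alpha$-H\"older semialgebraic or globally subanalytic function, and $u$ is of class $C^{s}$, then $F\circ u$ satisfies the analogue of (\ref{intro}) with $\alpha$ in place of $1/d$ (Theorem~\ref{thm:tame}).

Let us recall what was known. The absolute continuity of radicals goes back to F.~Colombini, E.~Jannelli and S.~Spagnolo~\cite{CJS} and to S.~Tarama~\cite{tarama}. Higher summability of the derivative was obtained in~\cite{CL} and, in the optimal form (\ref{gg}), in~\cite{GG}. Motivated by local solvability of systems, Spagnolo~\cite{spagnolo} asked whether roots of general polynomials are absolutely continuous. A.~Parusi\'nski and A.~Rainer proved that they are~\cite{PR16}. They then found the optimal range of spaces $W^{1,q}$ (see~\cite{PR18} and Theorem~\ref{thm:PR} below), and constructed selections of bounded variation in several variables~\cite{PR20}. More recently they showed that the map from $C^{d}$ coefficients to $W^{1,q}$ roots is continuous~\cite{PRcont,PRrep}, by arguments which give no rate. We refer to~\cite{PRsurvey} for a survey, including the case of real roots.

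All these results concern first derivatives, and correspond to $s=d$ in (\ref{intro}). In that case our estimate contains Theorem~\ref{thm:PR}, together with the weak $L^{d/(d-1)}$ endpoint proposed as an open problem in~\cite{GG}. For other orders, the closest results known to us concern the special functions $|u|$ and $|u|^{\alpha}$ of one real function $u$. We mention the threshold $1+1/q$ for the action of the absolute value on Besov spaces~\cite{BM}, the fractional estimates for powers in~\cite{RuSi,mironescu}, and the higher order estimates under flatness assumptions in~\cite{RSH}. To our knowledge no sharp result of order greater than one was available for the roots of (\ref{pol}).

As in~\cite{GG}, we prove a pointwise bound and estimate the measure of its level sets. However, we use neither Glaeser inequalities nor the factorization of $P$ on which~\cite{PR18} is based. We introduce a \emph{defect}, which vanishes where the error of local polynomial approximation decays as it does for a smooth function. When $u$ is a polynomial, the defect of $F\circ u$ at scale $h$ is supported in a layer of thickness $h$. We show that the set where the defect is large is still such a layer after a Lipschitz perturbation of $u$. Then we show that the cubes, of all sizes, in which these layers occur have bounded total volume. The reason is that a single Taylor polynomial describes $u$ at all scales around a point, so that the behavior seen from that point can change only a bounded number of times.

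Replacing a smooth map by its Taylor polynomials in order to use semialgebraic bounds is the method of Y.~Yomdin (see~\cite{YC}). The other main tools that we borrow are the maximal function of A.~P.~Calder\'on~\cite{calderon,DS}, and the decomposition of tame sets into quasi-convex pieces due to K.~Kurdyka~\cite{kurdyka,KP}.

Section~\ref{sec:statements} contains the statements and section~\ref{sec:proofs} the proofs. In section~\ref{sec:ex} we show that the exponents cannot be improved, and we point out a question that remains open.

\section{Notations and statements}\label{sec:statements}

We use the maximum norm $|\cdot|$ on $\re^{n}$ and $\re^{N}$, and the associated operator norm for differentials. The Lebesgue measure of a set $E$ is $|E|$. Cubes are closed, with sides parallel to the axes. We write $\ell(Q)$ for the side of $Q$, and we set $Q(x,h):=x+[-h,h]^{n}$ and $Q_{0}:=[0,1]^{n}$. For every $p>0$ the weak $L^{p}$ quasinorm is
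\[
\|\psi\|_{p,w}:=\sup_{M>0}M\,\bigl|\{x\in Q_{0}:|\psi(x)|>M\}\bigr|^{1/p}.
\]
The difference of order $m$ with step $z\in\re^{n}$ is $\Delta_{z}^{m}f$. Its $L^{q}$ norm is taken over the points $x$ such that $x$ and $x+mz$ lie in $Q_{0}$. For $m>\sigma>0$ and $q\geq1$, the Besov space $B^{\sigma}_{q,\infty}$ consists of the functions $f\in L^{q}(Q_{0})$ with $\|\Delta^{m}_{z}f\|_{L^{q}}=O(|z|^{\sigma})$.

For real $r>0$, let $\cP_{r}$ be the space of polynomials of degree strictly less than $r$, with scalar or vector values according to the context. If $k$ is the largest integer less than $r$, we write $C^{r}$ for the space $C^{k,r-k}$ of functions with bounded derivatives up to order $k$, the last ones being $(r-k)$-H\"older continuous. Thus, from now on, $C^{d}$ means $C^{d-1,1}$. For a continuous function $f$ on $Q_{0}$ we set
\[
E_{r}(f,Q):=\inf_{q\in\cP_{r}}\max_{Q}|f-q|,
\qquad
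\cN_{r}f(x):=\sup_{x\in Q\subseteq Q_{0}}\frac{E_{r}(f,Q)}{\ell(Q)^{r}}.
\]
If $\cN_{r}f(x)$ is finite, the best approximations on cubes shrinking to $x$ converge, as one sees by summing a geometric series for each coefficient (see~\cite{DS}). The limit $q_{x}\in\cP_{r}$ satisfies
\begin{equation}\label{taylor}
|f(y)-q_{x}(y)|\leq C(n,r)\,\cN_{r}f(x)\,|y-x|^{r}\qquad\forall y\in Q_{0}.
\end{equation}

Let $\Lambda(y)$ be the unordered $d$-tuple of the roots of $P(y,\cdot)$. We define $E_{r}(\Lambda,Q)$ as the infimum of all $\ep$ for which there exist $q_{1},\ldots,q_{d}\in\cP_{r}$ with the following property: at each $y\in Q$ the roots can be numbered so that $|\lambda_{\nu}(y)-q_{\nu}(y)|\leq\ep$ for every $\nu$. Then $\cN_{r}\Lambda$ is defined as above.

The regularity of the coefficients is measured in a similar way. For $s>1$ and a continuously differentiable map $u:\re^{n}\to\re^{N}$ we set
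\[
\cG_{s}u(x):=\inf_{T\in\cP_{s}}\sup_{y\neq x}\frac{|\nabla u(y)-\nabla T(y)|}{|y-x|^{s-1}},
\qquad
[u]_{s}:=\|\nabla u\|_{\infty}+\Bigl(\int_{Q_{0}}(\cG_{s}u)^{\frac{1}{s-1}}\Bigr)^{s-1}.
\]
By Taylor's formula, $[u]_{s}\leq C\|u\|_{C^{s}}$. If $s$ is an integer, $q\geq1$ and $(s-1)q>n$, then also $[u]_{s}\leq C\|u\|_{W^{s,q}}$. Indeed, by Sobolev embedding, on each cube $Q$ there is $T\in\cP_{s}$ such that $|\nabla u-\nabla T|$ is at most $C\ell(Q)^{s-1}$ times the $L^{q}$ mean of $\nabla^{s}u$. As in (\ref{taylor}), it follows that $(\cG_{s}u)^{q}$ is controlled by the Hardy--Littlewood maximal function of $|\nabla^{s}u|^{q}$. So $\cG_{s}u$ is in weak $L^{q}$, and $q>1/(s-1)$. Maps of class $C^{s}$ or $W^{s,q}$ given only on $Q_{0}$ are first extended to $\re^{n}$.

The reference result on the regularity of roots is the following one, from~\cite{PR18}.

\begin{thmbibl}\label{thm:PR}
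Let $n=1$, and let the coefficients of (\ref{pol}) be of class $C^{d-1,1}$. Then every continuous root belongs to $W^{1,q}((0,1))$ for every $1\leq q<d/(d-1)$.
\end{thmbibl}

Our main result treats all orders at once.

\begin{thm}[Roots of polynomials]\label{thm:roots}
Let $d\geq2$ and $s>1$. Let $a=(a_{1},\ldots,a_{d}):\re^{n}\to\C^{d}$ satisfy $[a]_{s}<\infty$, and $|a|\leq A$ in $Q_{0}$. Set
\[
r:=\frac{s}{d},\qquad p:=\frac{d}{s-1},
\]
and let $m>r$ be an integer. Then there is a constant $C=C(n,d,s,m,A)$ such that
\[
\|\cN_{r}\Lambda\|_{p,w}\leq C[a]_{s}^{1/d}.
\]
Moreover, every continuous root $\lambda:Q_{0}\to\C$ of (\ref{pol}) satisfies
\[
\|\cN_{r}\lambda\|_{p,w}\leq C[a]_{s}^{1/d},
\qquad
\|\Delta_{z}^{m}\lambda\|_{L^{p}}\leq C[a]_{s}^{1/d}|z|^{r}\quad\forall z\in\re^{n}.
\]
\end{thm}

Neither exponent can be improved, even for radicals in one variable.
\begin{itemize}
\item In Example~\ref{ex:p} the coefficients are polynomials, and $\cN_{r}\lambda\notin L^{p}$.
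\item In Example~\ref{ex:r} the coefficients are of class $C^{s}$, and both estimates fail for every order greater than $r$, whatever the summability exponent.
\end{itemize}

We call a set or a map \emph{tame} if it is definable in $\re_{\rm an}^{\re}$, the real field with restricted analytic functions and all real powers~\cite{miller,vdDM}. Semialgebraic and globally subanalytic maps are tame. Theorem~\ref{thm:roots} comes from the following general principle.

\begin{thm}[Tame functions of smooth maps]\label{thm:tame}
Let $\alpha\in(0,1]$, let $X\subseteq\re^{N}$, and let $F_{1},\ldots,F_{J}:X\to\re$ be tame and $\alpha$-H\"older continuous. Let $s>1$, set
\[
r:=\alpha s,\qquad p:=\frac{1}{\alpha(s-1)},
\]
and let $m>r$ be an integer. Then there is a constant $C$, depending only on $n$, $s$, $\alpha$, $m$ and the functions $F_{i}$, with the following property.

Let $u:\re^{n}\to\re^{N}$ satisfy $[u]_{s}<\infty$ and $u(Q_{0})\subseteq X$. Let $f:Q_{0}\to\re$ be a continuous function such that $f(x)\in\{F_{1}(u(x)),\ldots,F_{J}(u(x))\}$ for every $x$. Then
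\[
\|\cN_{r}f\|_{p,w}\leq C[u]_{s}^{\alpha},
\qquad
\|\Delta_{z}^{m}f\|_{L^{p}}\leq C[u]_{s}^{\alpha}|z|^{r}\quad\forall z\in\re^{n}.
\]
\end{thm}

For example, the theorem applies with $\alpha=1$ to the eigenvalues of Hermitian matrices, to singular values, and to the distance from a semialgebraic set. The choice $u(x)=x$ shows that it is false for general H\"older functions.

We now translate Theorem~\ref{thm:roots} into more familiar terms.

\begin{cor}[Regularity in classical scales]\label{cor:scales}
Let $\lambda$ be a continuous root as in Theorem~\ref{thm:roots}.
\begin{enumerate}
\renewcommand{\labelenumi}{(\arabic{enumi})}
\item For every $q\in[1,\infty]$ we have $\lambda\in B^{\sigma}_{q,\infty}$, where
\[
\sigma=\min\Bigl\{\frac{s}{d},\ \frac1d+\frac1q\Bigr\}.
\]
\item For every $\ep\in(0,1)$, outside a set of measure at most $\ep$, the root $\lambda$ coincides with a function whose $C^{s/d}$ norm is at most $C\ep^{-(s-1)/d}$, with $C$ independent of $\ep$.
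\item If $s=jd$ for an integer $j$, the approximate derivatives of order $j$ of $\lambda$ belong to weak $L^{d/(jd-1)}$. For $j=1$ they are the distributional derivatives.
\item If $n=1$, then $\sum_{i}E_{r}(\lambda,I_{i})^{1/r}$ is bounded over all partitions of $[0,1]$ into intervals $I_{i}$. In particular, $\lambda$ has finite $d/s$-variation when $s\leq d$. For every $s$ and every positive integer $\nu$, there is a piecewise polynomial of degree less than $r$, with $\nu$ pieces, at uniform distance $O(\nu^{-s/d})$ from $\lambda$.
\end{enumerate}
\end{cor}

Statement (3) improves the hypothesis of Theorem~\ref{thm:PR} as well: for $n=1$ and $d\geq3$, coefficients in $W^{d,1}$ are enough.

Our last result concerns the dependence on the coefficients. As in~\cite{PRcont}, we compare unordered tuples through Almgren's bi-Lipschitz embedding $\Phi$. For each $\vartheta$ in a fixed finite set of unit complex numbers containing $1$, the vector $\Phi(\Lambda)$ lists the numbers $\operatorname{Re}(\vartheta\lambda_{\nu})$ in increasing order.

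\begin{cor}[Optimal stability]\label{cor:stab}
Let $s>d$, and let $1\leq q<d/(d-1)$ with $q\neq s/(s-1)$. Let $a$ and $\tilde a$ lie in a bounded subset of $C^{s}$, and let $\Lambda$ and $\tilde\Lambda$ be the corresponding roots. Then
\[
\|\Phi(\Lambda)-\Phi(\tilde\Lambda)\|_{W^{1,q}(Q_{0})}\leq C\,\|a-\tilde a\|_{L^{\infty}(Q_{0})}^{\beta},
\qquad
\beta:=\min\Bigl\{\frac1d-\frac1s,\ \frac1d+\frac1q-1\Bigr\}.
\]
For $q=s/(s-1)$ the same bound holds for the weak $L^{q}$ quasinorm of the gradient.
\end{cor}

Example~\ref{ex:stab} shows that $\beta$ is optimal, and that the assumption $s>d$ is needed.

\section{Proofs}\label{sec:proofs}

\subsection{Technical preliminaries}

A \emph{tame family} is the family of fibers of a tame set, or of a tame map, over a finite dimensional space of parameters. We use the following known facts.

\begin{itemize}
\item[(T1)] Sets and maps defined from tame ones by first order formulas (for instance by suprema, infima, limits or derivatives) are tame. In a tame family of nonempty sets one can choose one point of each set in a tame way. For every $j$, a tame function on $\re^{n}$ is $j$ times continuously differentiable outside a closed tame set of measure zero. In a tame family of subsets of $\re$ the number of connected components is uniformly bounded. In a tame family of continuous functions on $\re$, so is the number of intervals of monotonicity. See~\cite{vdDM}.

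\item[(T2)] A tame function of one variable $\theta$ is either zero for large $\theta$, or asymptotic to $c\,\theta^{\nu}$ as $\theta\to+\infty$, for some real $c\neq0$ and $\nu$. See~\cite{miller}.

\item[(T3)] For every tame family of sets there is $C_{0}$ such that each set of the family is the union of at most $C_{0}$ pieces with the following property. Any two points $\xi,\xi'$ of a piece are joined, within that piece, by an arc of length at most $C_{0}|\xi-\xi'|$. This is the decomposition of~\cite{kurdyka}, in the version with parameters of~\cite[Theorem~1.2]{KP}.
\end{itemize}

Radii, thresholds and coefficients of polynomials of bounded degree are always counted among the parameters. Hence the constants provided by these facts do not depend on them.

\begin{lemma}[Uniform bounds in tame families]\label{lemma:tame}
In each of the following statements, $C$ depends only on the tame family involved.
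\begin{enumerate}
\renewcommand{\labelenumi}{(\arabic{enumi})}
\item If $Y\subseteq Q(x,\rho)$ belongs to a tame family of sets, and $0<h\leq\rho$, then $|Y+Q(0,h)|\leq|Y|+Ch\rho^{n-1}$.
\item If $\psi$ belongs to a tame family of continuously differentiable functions on open subsets of $\re$, then $|\{|\psi'|>M|\psi|\}|\leq C/M$ for every $M>0$.
\item Let $c:(0,1]\to\re$ belong to a tame family, and let $M>0$. If $|c(h)-c(h')|\leq M$ whenever $h/2\leq h'\leq h$, then $|c(h)-c(1)|\leq CM$ for every $h$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1) we enlarge $Y$ in one coordinate direction at a time. At each step the set meets every line in that direction in a bounded number of intervals, and the length of each interval grows by $2h$. Fubini's theorem gives the result.

In (2), the zeroes of $\psi$ that belong to the set are isolated. After removing them we are left with a bounded number of intervals, and we must bound their lengths. Consider all pairs $(\psi,M)$, and all compact intervals of length $\theta/M$ on which $|\psi'|>M|\psi|>0$. Let $\Omega(\theta)$ be the infimum of $\max|\psi|/\min|\psi|$ over them. If such intervals existed for every $\theta$, then $\Omega$ would be a tame function with $\Omega(\theta)\geq e^{\theta}$, contrary to (T2).

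For (3), let $\Omega(\theta)$ be the supremum of $|c(h)-c(h')|/M$ over all pairs $(c,M)$ satisfying the assumption, and all $h/\theta\leq h'\leq h\leq1$. The function $\Omega$ is tame and nondecreasing for $\theta\geq1$, and $\Omega(\theta)\leq1+\log_{2}\theta$. By (T2) it is bounded.
\end{proof}

The next lemma says that a tame set which is thin along horizontal planes is also thin along all Lipschitz graphs of small slope, tame or not. We set $B^{\rho}:=\{x:\dist(x,B)<\rho\}$.

\begin{lemma}[Lipschitz graphs]\label{lemma:graph}
For every tame family of subsets of $\re^{n}\times\re^{N}$, and every $\Gamma\geq1$, there exist $\ep>0$ and $C$ with the following property. Let $S$ be a set of the family such that
\begin{equation}\label{porous}
\forall(x,c)\in\re^{n}\times\re^{N}\quad\exists\,x'\in Q(x,\Gamma)\quad\text{with}\quad\dist((x',c),S)\geq1.
\end{equation}
Let $v:\re^{n}\to\re^{N}$ be $\ep$-Lipschitz, and let $B:=\{x:(x,v(x))\in S\}$. Then
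\[
|B^{\rho}\cap Q|\leq C\rho\,\ell(Q)^{n-1}
\]
for every $\rho\geq1$ and every cube $Q$.
\end{lemma}

\begin{proof}
The function $\sigma:=\min\{1,\dist(\cdot,S)\}$ is tame and $1$-Lipschitz. For $l=1,\ldots,n$, let $S_{l}$ be the set of points $(x,c)$ such that the oscillation of $\sigma$ on the segment $\{(x+\tau e_{l},c):|\tau|\leq\Gamma\}$ is at least $1/n$. If $(x,c)\in S$, we join $x$ to the point $x'$ of (\ref{porous}) by $n$ segments parallel to the axes. Along this path $\sigma(\cdot,c)$ goes from $0$ to $1$. Hence
\begin{equation}\label{near}
(z,c)\in S_{l}\quad\text{for some $l$ and some $z\in Q(x,\Gamma)$}.
\end{equation}

Let us fix $l$, and write points as $(t,w)$, where $t=x_{l}$ and $w$ collects all other coordinates, including $c$. By (T1), the total variation of $\sigma(\cdot,w_{0})$ is at most a constant $V\geq1$, for every $w_{0}$. Consider an arc in $S_{l}$ along which $|w-w_{0}|\leq1/(4n)$. For every value of $t$ taken on the arc, $\sigma(\cdot,w_{0})$ oscillates by at least $1/(2n)$ in $[t-\Gamma,t+\Gamma]$. Therefore these values fill an interval of length at most $\Gamma':=4n\Gamma V$.

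We apply (T3) to the family of sets $\{(\eta t,w):(t,w)\in S_{l}\}$, with $\eta>0$ as a further parameter. We obtain $C_{0}$, and then we choose $\eta:=1/(8nC_{0}\Gamma')$. In this way $S_{l}$ is divided into at most $C_{0}$ pieces. Two points $(t,w)$ and $(\tilde t,\tilde w)$ of the same piece are joined by an arc in $S_{l}$ whose $w$-component has length at most $C_{0}(\eta|t-\tilde t|+|w-\tilde w|)$. Cutting it into arcs whose $w$-component has length at most $1/(4n)$, we find
\[
|t-\tilde t|\leq\Gamma'\bigl(1+4nC_{0}\eta|t-\tilde t|+4nC_{0}|w-\tilde w|\bigr).
\]
By the choice of $\eta$, this gives
\begin{equation}\label{rough}
|t-\tilde t|\leq C_{*}(1+|w-\tilde w|),\qquad C_{*}:=8nC_{0}\Gamma'.
\end{equation}

Now we set $\ep:=1/(2C_{*})$. We classify each $x\in B$ according to the index $l$ and the piece containing the point $(z,v(x))$ given by (\ref{near}). The number of classes is bounded. Let $x$ and $\tilde x$ be in the same class, and let $x_{\perp}$ denote the coordinates of $x$ other than $x_{l}$. From (\ref{rough}) we get
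\[
|x_{l}-\tilde x_{l}|\leq2\Gamma+C_{*}\bigl(1+2\Gamma+|x_{\perp}-\tilde x_{\perp}|+\ep|x-\tilde x|\bigr),
\]
and hence $|x_{l}-\tilde x_{l}|\leq C(1+|x_{\perp}-\tilde x_{\perp}|)$. So the $\rho$-neighborhood of the class meets each line parallel to $e_{l}$ in a set of diameter at most $C\rho$. We conclude by Fubini's theorem.
\end{proof}

\subsection{Key estimates}

We adopt the notations of Theorem~\ref{thm:tame}, and $C$ denotes constants with the dependence allowed there. After multiplication by a constant, the H\"older constants of the $F_{i}$ are at most $1$. We can also assume that $X=\re^{N}$, because the extension $c\mapsto\inf_{c'\in X}\{F_{i}(c')+|c-c'|^{\alpha}\}$ is tame and has H\"older constant at most $1$.

Let us set $\kappa:=2^{-(m+r)/2}$, so that $2^{-m}<\kappa<2^{-r}$, and
\[
e(\varphi;x,h):=E_{m}(\varphi,Q(x,h)).
\]
For a continuous map $u:\re^{n}\to\re^{N}$, with $f_{i}:=F_{i}\circ u$, we define the \emph{defect}
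\begin{align*}
\cD(u;x,h):={}&\sum_{i}\bigl[e(f_{i};x,h)-\kappa\,e(f_{i};x,2h)\bigr]_{+}\\
&+\sum_{i<j}\Bigl[\max_{Q(x,h)}|f_{i}-f_{j}|-2\min_{Q(x,h)}|f_{i}-f_{j}|\Bigr]_{+}.
\end{align*}
The first sum detects singularities of the functions $f_{i}$. The second one detects the places where a continuous selection could pass from one of them to another. The defect of a constant map is zero, and there is $C_{1}=C_{1}(J)$ such that
\begin{equation}\label{stable}
|\cD(u;x,h)-\cD(\tilde u;x,h)|\leq C_{1}\max_{Q(x,2h)}|u-\tilde u|^{\alpha}.
\end{equation}

\begin{lemma}[Polynomial maps]\label{lemma:pol}
There is $\Gamma\geq1$ such that, for every $T\in\cP_{s}$, every $x\in\re^{n}$ and every $h>0$, there exists $x'\in Q(x,\Gamma h)$ with $\cD(T;z,h)=0$ for all $z\in Q(x',h)$.
\end{lemma}

\begin{proof}
The functions $f_{i}=F_{i}\circ T$ range in a tame family. Let $Y_{0}$ be the closed null set of points near which one of them fails to have $m+1$ continuous derivatives. Let $\psi$ run over the differences $f_{i}-f_{j}$ and the derivatives $\partial^{\gamma}f_{i}$ with $|\gamma|=m$. Given $\eta\in(0,1)$, let $Y$ be the union of $Y_{0}$ and of the sets
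\[
\Bigl\{y\notin Y_{0}:|\partial_{l}\psi(y)|>\frac{\eta}{12nh}\,|\psi(y)|\Bigr\},\qquad l=1,\ldots,n.
\]
We apply statement~(2) of Lemma~\ref{lemma:tame} on lines parallel to $e_{l}$, and then statement~(1). For $\Gamma\geq3$, the points of $Q(x,\Gamma h)$ within distance $3h$ of $Y$ have measure at most $C(\eta)\Gamma^{n-1}h^{n}$. If $\Gamma$ is large, there is therefore $x'\in Q(x,\Gamma h)$ such that $Q(x',3h)$ does not meet $Y$. Gronwall's lemma on segments gives
\[
|\psi(y)-\psi(z)|\leq\eta|\psi(z)|\qquad\forall y,z\in Q(x',3h).
\]

Let $z\in Q(x',h)$. The last inequality shows that the second sum in $\cD(T;z,h)$ vanishes. Let $\pi$ be the homogeneous part of degree $m$ of the Taylor polynomial of $f_{i}$ at $z$. Since $e(\cdot;0,1)$ is a norm on homogeneous polynomials of degree $m$, Taylor's formula yields
\[
|e(f_{i};z,\rho)-\rho^{m}e(\pi;0,1)|\leq C\eta\,\rho^{m}e(\pi;0,1)\qquad\forall\rho\leq2h.
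\]
As $\kappa>2^{-m}$, the first sum vanishes too, provided that $\eta$ was chosen small enough in terms of $n$, $m$ and $r$.
\end{proof}

\begin{prop}[Estimate at one scale]\label{prop:one}
There exist $K_{0}$ and $C_{2}\geq1$ with the following property. Let $T\in\cP_{s}$, let $L$ and $h$ be positive, let $v:\re^{n}\to\re^{N}$ be $L$-Lipschitz, and let
\[
B:=\{x:\cD(T+v;x,h)>K_{0}(Lh)^{\alpha}\}.
\]
Then $|B^{\rho}\cap Q|\leq C_{2}\,\rho\,\ell(Q)^{n-1}$ for every $\rho\geq h$ and every cube $Q$.
\end{prop}

\begin{proof}
Consider the tame family, with parameters $T$, $h$ and $\delta>0$, of the sets
\[
S:=\{(\xi,c):\cD(T+\delta c;h\xi,h)>C_{1}\delta^{\alpha}\}.
\]
If $(\xi,c')\in S$ and $|c-c'|\leq1$, then $\cD(T+\delta c;h\xi,h)>0$ by (\ref{stable}). So Lemma~\ref{lemma:pol}, applied to $T+\delta c$, shows that $S$ satisfies (\ref{porous}).

Let $\ep$ be given by Lemma~\ref{lemma:graph}. We choose $\delta:=Lh/\ep$ and $K_{0}:=C_{1}(\ep^{-\alpha}+2)$. The map $\tilde v(\xi):=v(h\xi)/\delta$ is $\ep$-Lipschitz. Moreover $|v-v(x)|\leq2Lh$ in $Q(x,2h)$. By (\ref{stable}), if $x=h\xi\in B$, then $(\xi,\tilde v(\xi))\in S$. The conclusion follows from Lemma~\ref{lemma:graph} by scaling.
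\end{proof}

A Lipschitz map from any subset of $\re^{n}$ to $\re^{N}$ extends to $\re^{n}$ with the same constant. We can therefore use Proposition~\ref{prop:one} when $v$ is $L$-Lipschitz only on a set containing all the cubes $Q(x,2h)$ under consideration.

From now on $u$ is the map of Theorem~\ref{thm:tame}. We assume that it is not constant, since otherwise $f$ is constant. We set
\[
g(x):=\max\{\cG_{s}u(x),\|\nabla u\|_{\infty}\},
\qquad
I:=\int_{Q_{0}}g^{1/(s-1)}\leq C[u]_{s}^{1/(s-1)}.
\]
Wherever $g(x)$ is finite there is a unique $T_{x}\in\cP_{s}$ such that, for every $y$,
\begin{equation}\label{Tx}
|\nabla u(y)-\nabla T_{x}(y)|\leq g(x)|y-x|^{s-1},
\qquad
|u(y)-T_{x}(y)|\leq g(x)|y-x|^{s}.
\end{equation}
Bounded sets of polynomials in $\cP_{s}$ are relatively compact. It follows that $g$ is lower semicontinuous, and that $x\mapsto T_{x}$ is continuous on each set $\{g\leq H\}$.

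The next result, in which all scales are summed without any loss, is the main step of the proof.

\begin{prop}[Packing of critical cubes]\label{prop:pack}
There exist $K\geq C_{1}$ and $C$ with the following property. Let $H>0$. Let $h(\ell)$ be either a positive constant, or the function $\ell/\omega$ for some $\omega\geq1$, and set
\[
\theta(\ell):=\bigl(H\,h(\ell)\,\ell^{s-1}\bigr)^{\alpha}.
\]
A dyadic cube $Q\subseteq Q_{0}$ of side $\ell\geq h(\ell)$ is called \emph{critical} if $H/2<\min_{Q}g\leq H$, and the set
\[
B(Q):=\{z\in Q:\cD(u;z,h(\ell))>K\theta(\ell)\}
\]
is not empty. Then
\begin{equation}\label{thin}
|B(Q)|\leq C\,\frac{h(\ell)}{\ell}\,|Q|\qquad\text{for every critical cube $Q$},
\end{equation}
\begin{equation}\label{pack}
\sum_{Q\ \mathrm{critical}}|Q|\leq C\,|U_{H}|,\qquad\text{where }U_{H}:=\{x\in Q_{0}:g(x)>H/2\}.
\end{equation}
\end{prop}

\begin{proof}
Let $X_{H}:=\{x\in Q_{0}:g(x)\leq H\}$, which we can assume to be nonempty. A critical cube $Q$ contains a point $x_{0}\in X_{H}$, and $u-T_{x_{0}}$ is $H(3\ell)^{s-1}$-Lipschitz in $Q(x_{0},3\ell)$. Thus (\ref{thin}) follows from Proposition~\ref{prop:one} when $K$ is large. We prove (\ref{pack}) in four steps.

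\medskip\noindent\emph{Active scales.}
For $x\in Q_{0}$ we choose a nearest point $\bar x\in X_{H}$, in a Borel way, and we set $T^{x}:=T_{\bar x}$. If $\ell\geq|x-\bar x|$, then (\ref{Tx}) gives
\begin{equation}\label{approx}
\begin{aligned}
|\nabla u-\nabla T^{x}|&\leq H(4\ell)^{s-1}&&\text{in }Q(x,3\ell),\\
|u-T^{x}|&\leq H(2\ell)^{s}&&\text{in }Q(x,\ell).
\end{aligned}
\end{equation}
For every real $\ell>0$, let $A_{\ell}$ be the Borel set of points $x\in Q_{0}$ such that $\ell\geq\max\{h(\ell),|x-\bar x|\}$, and there is a pair $(z,c)$ with
\[
z\in Q(x,\ell),\qquad|c|\leq H(2\ell)^{s},\qquad\cD(T^{x}+c;z,h(\ell))>\frac{K}{2}\,\theta(\ell).
\]
We call such a pair a \emph{witness} for $x$.

For fixed $x$, the set $\{\ell:x\in A_{\ell}\}$ belongs to a tame family. The parameters are $x$, $\bar x$, the coefficients of $T^{x}$, the numbers $H$ and $K$, and the constant which defines $h(\ell)$. Hence this set has a bounded number of boundary points. If $R>1$ and $x\in A_{\ell}\setminus A_{\ell/R}$, one of these points lies in $[\ell/R,\ell]$. Therefore
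\begin{equation}\label{changes}
\#\{\ell\in2^{\mathbb Z}:x\in A_{\ell}\setminus A_{\ell/R}\}\leq C(1+\log_{2}R)\qquad\forall x\in Q_{0}.
\end{equation}

\medskip\noindent\emph{Critical cubes are active.}
We claim that a critical cube $Q$ of side $\ell$ is contained in $A_{\ell}$. Take $x\in Q$ and $z\in B(Q)$. Since $Q$ meets $X_{H}$, we have $|x-\bar x|\leq\ell$. Set $c:=u(z)-T^{x}(z)$. By (\ref{approx}) we have $|c|\leq H(2\ell)^{s}$, and $|u-T^{x}-c|\leq CHh(\ell)\ell^{s-1}$ in $Q(z,2h(\ell))$. By (\ref{stable}), the pair $(z,c)$ is a witness for $x$ when $K$ is large.

\medskip\noindent\emph{Active points are sparse.}
Set $R:=4C_{2}$. We claim that, if $K$ is large, every cube $Q$ of side $R\ell$ which contains a point $x_{0}\in X_{H}$ satisfies
\begin{equation}\label{sparse}
|Q\cap A_{\ell}|\leq\frac12|Q|.
\end{equation}
We can assume that $h:=h(\ell)\leq\ell$, because otherwise $A_{\ell}$ is empty. Among the witnesses for points of $Q\cap A_{\ell}$, we choose a maximal family $(z_{i},c_{i})$ such that $|z_{i}-z_{j}|\geq\ell$ for $i\neq j$. Let $x_{i}$ be the corresponding points. By (\ref{approx}), the vectors
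\[
w_{i}:=T^{x_{i}}(z_{i})+c_{i}-u(z_{i})
\]
have norm at most $2H(2\ell)^{s}$. So there is a $CH\ell^{s-1}$-Lipschitz map $w$ on $\re^{n}$ with $w(z_{i})=w_{i}$ for all $i$.

The map $u+w-T^{x_{i}}-c_{i}$ vanishes at $z_{i}$, and it is $CH\ell^{s-1}$-Lipschitz in $Q(z_{i},2h)$. From (\ref{stable}) we deduce that
\[
\cD(u+w;z_{i},h)>(K/2-C)\,\theta(\ell).
\]
On the other hand, $v:=u+w-T_{x_{0}}$ is $L$-Lipschitz in $Q(x_{0},4R\ell)$, with $L=CH(R\ell)^{s-1}$, and this cube contains every $Q(z_{i},2h)$. If $K$ is large in terms of $R$, all the points $z_{i}$ lie in the set $B$ of Proposition~\ref{prop:one}. By maximality, $Q\cap A_{\ell}\subseteq B^{2\ell}$. Hence
\[
|Q\cap A_{\ell}|\leq2C_{2}\,\ell\,(R\ell)^{n-1}=\frac12|Q|.
\]

\medskip\noindent\emph{Conclusion.}
Let $Q$ be a critical cube of side $\ell$. It is contained in $U_{H}\cap A_{\ell}$, and by (\ref{sparse}) at least half of it lies outside $A_{\ell/R}$. Dyadic cubes of equal side do not overlap. Thus
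\[
\sum_{Q\ \mathrm{critical}}|Q|\leq2\sum_{\ell\in2^{\mathbb Z}}\bigl|U_{H}\cap(A_{\ell}\setminus A_{\ell/R})\bigr|\leq C|U_{H}|,
\]
where the last inequality follows by integrating (\ref{changes}) over $U_{H}$.
\end{proof}

\begin{prop}[Size of the defect]\label{prop:defect}
Let $G(z):=\sup h^{-r}\cD(u;z,h)$, where $h$ runs over the numbers $2^{-j}$ with $j\geq0$. Then, for each such $h$,
\[
\|G\|_{p,w}^{p}\leq CI,
\qquad
\int_{Q_{0}}\cD(u;z,h)^{p}\,dz\leq CI\,h^{rp}.
\]
\end{prop}

\begin{proof}
We repeatedly use the identities $\alpha p=1/(s-1)$ and $rp=\alpha p+1$. Throughout the proof $H$ runs over $2^{\mathbb Z}$, so that
\begin{equation}\label{sumH}
\sum_{H}H^{1/(s-1)}|U_{H}|\leq CI.
\end{equation}

\medskip\noindent\emph{Choice of a critical cube.}
Suppose that $z\in Q_{0}$, $h=2^{-j}\leq1$ and $\mu>0$ satisfy
\begin{equation}\label{mu}
\cD(u;z,h)>2K(\mu h)^{\alpha}.
\end{equation}
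We claim that either $g(z)>\mu h^{1-s}$, or there exist $H$ and a dyadic cube $Q\ni z$ of side $\ell\geq h$ such that
\begin{equation}\label{stop}
H/2<\min_{Q}g\leq H,\qquad 2^{1-s}\mu<H\ell^{s-1}<2\mu.
\end{equation}
In the second case $Q$ is critical and $z\in B(Q)$, for any function $h(\cdot)$ as in Proposition~\ref{prop:pack} with $h(\ell)=h$.

To prove the claim, set $L(Q):=\ell(Q)^{s-1}\min_{Q}g$, and consider a chain of dyadic cubes containing $z$, of sides $h,2h,\ldots,1$. If $g(z)\leq\mu h^{1-s}$, the smallest cube has $L(Q)\leq\mu$. Comparing $u$ with a constant in (\ref{stable}), we get
\begin{equation}\label{crude}
\cD(u;z,h)\leq2C_{1}(h\|\nabla u\|_{\infty})^{\alpha}.
\end{equation}
Hence $\mu<\|\nabla u\|_{\infty}\leq L(Q_{0})$. So the largest cube $Q$ of the chain with $L(Q)\leq\mu$ has a parent $Q'$, and $L(Q)\geq2^{1-s}L(Q')>2^{1-s}\mu$. This gives (\ref{stop}).

\medskip\noindent\emph{Weak type estimate.}
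If $G(z)>2KM^{\alpha}$, then (\ref{mu}) holds for some $h$, with $\mu=Mh^{s-1}$. Thus either $g(z)>M$, or $z\in B(Q)$ for a cube which is critical with respect to some $H$ and to $h(\ell)=\ell/\omega$. Here $\omega$ is a power of $2$ with $2^{1-s}M<H\omega^{s-1}<2M$. For each $H$ there is a bounded number of such $\omega$, and they satisfy $1/\omega\leq C(H/M)^{1/(s-1)}$. By (\ref{thin}), (\ref{pack}) and (\ref{sumH}), the subset of $Q_{0}$ where $G>2KM^{\alpha}$ has measure at most
\[
|\{x\in Q_{0}:g(x)>M\}|+C\sum_{H}\Bigl(\frac{H}{M}\Bigr)^{1/(s-1)}|U_{H}|\leq CI\,(M^{\alpha})^{-p}.
\]

\medskip\noindent\emph{Strong type estimate.}
Now $h$ is fixed, and we take $h(\ell)\equiv h$. At a point where the defect is positive, we define $\mu$ by $\cD(u;z,h)=4K(\mu h)^{\alpha}$. In the first alternative of the claim we have $\cD(u;z,h)^{p}\leq Ch^{rp}g(z)^{1/(s-1)}$. In the second one, $z\in B(Q)$ and
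\[
\cD(u;z,h)^{p}\leq C(Hh\ell^{s-1})^{\alpha p}=Ch^{\alpha p}H^{1/(s-1)}\ell.
\]
Since $\ell\,|B(Q)|\leq Ch|Q|$, we obtain
\[
\int_{Q_{0}}\cD(u;z,h)^{p}\,dz\leq CIh^{rp}+Ch^{\alpha p+1}\sum_{H}H^{1/(s-1)}\sum_{Q\ \mathrm{critical}}|Q|\leq CIh^{rp}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:tame}}

We recall that $f_{i}=F_{i}\circ u$, and we set $M(x):=G(x)+g(x)^{\alpha}$. By Proposition~\ref{prop:defect} we have
\begin{equation}\label{M}
\|M\|_{p,w}\leq CI^{1/p}\leq C[u]_{s}^{\alpha}.
\end{equation}

\medskip\noindent\emph{Approximation by polynomials of degree less than $m$.}
By the definition of the defect,
\[
e(f_{i};x,h)\leq\cD(u;x,h)+\kappa\,e(f_{i};x,2h).
\]
Also $e(f_{i};x,1)\leq\|\nabla u\|_{\infty}^{\alpha}$. For $h=2^{-j}$ it follows that
\[
e(f_{i};x,h)\leq\sum_{k=0}^{j-1}\kappa^{k}\cD(u;x,2^{k}h)+\kappa^{j}\|\nabla u\|_{\infty}^{\alpha}.
\]
We have $2^{r}\kappa<1$, and the $L^{p}$ quasinorm raised to the power $\min\{p,1\}$ is subadditive. Hence Proposition~\ref{prop:defect} gives
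\begin{equation}\label{em}
e(f_{i};x,h)\leq CM(x)h^{r},
\qquad
\|e(f_{i};\cdot,h)\|_{L^{p}(Q_{0})}\leq C[u]_{s}^{\alpha}h^{r}.
\end{equation}
By monotonicity these bounds hold for every $h\in(0,1]$.

\medskip\noindent\emph{Lowering the degree.}
Let us fix $x$ with $M:=M(x)<\infty$. The function $\varphi(y):=F_{i}(T_{x}(x+y))$ belongs to a tame family. By (\ref{Tx}) it differs from $f_{i}(x+y)$ by at most $M|y|^{r}$. Therefore $e(\varphi;0,h)\leq CMh^{r}$ for $h\leq1$. Let
\[
q_{h}(y)=\sum_{|\gamma|<m}c_{\gamma}(h)\,y^{\gamma}
\]
be a best approximation of $\varphi$ in $Q(0,h)$, chosen in a tame way with respect to $h$ and the parameters. Comparing $q_{h}$ and $q_{h'}$ in $Q(0,h')$, we find
\[
|c_{\gamma}(h)-c_{\gamma}(h')|\leq CMh^{r-|\gamma|}\qquad\text{for }h/2\leq h'\leq h\leq1.
\]
The oscillation of $\varphi$ in $Q(0,1)$ is at most $CM$, so that $|c_{\gamma}(1)|\leq CM$ for $\gamma\neq0$. We deduce that
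\[
|c_{\gamma}(h)|\leq CMh^{r-|\gamma|}\qquad\text{whenever }|\gamma|\geq r.
\]
For $|\gamma|>r$ this follows by summing a geometric series. For $|\gamma|=r$, where plain summation would lose a logarithm, it follows from statement~(3) of Lemma~\ref{lemma:tame}. Removing these monomials from $q_{h}$, we obtain
\begin{equation}\label{er}
E_{r}(f_{i},Q(x,h))\leq CM(x)h^{r}\qquad\forall h\in(0,1].
\end{equation}

\medskip\noindent\emph{Continuous selections.}
Let $V$ be a compact connected subset of $Q_{0}\cap Q(x,h)$. We join two indices $i$ and $j$ if $f_{i}=f_{j}$ at some point of $V$, and we call \emph{classes} the connected components of the resulting graph. If $i$ and $j$ are joined, the corresponding term in the second sum of the defect equals $\max_{Q(x,h)}|f_{i}-f_{j}|$. Hence
\begin{equation}\label{class}
|f_{i}-f_{j}|\leq\cD(u;x,h)\quad\text{in $V$, whenever $i$ and $j$ are in the same class}.
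\end{equation}
Functions of different classes never agree in $V$. Since $V$ is connected and $f$ is continuous, $f$ takes all its values in $V$ from the functions of a single class. So there is an index $i$ such that
\begin{equation}\label{sel}
|f-f_{i}|\leq\cD(u;x,h)\quad\text{in }V.
\end{equation}

Given a cube $Q$ with $x\in Q\subseteq Q_{0}$, we take $V=Q$, and we let $h$ be the least power of $2$ with $h\geq\ell(Q)$. Then (\ref{er}) and (\ref{sel}) give $\cN_{r}f(x)\leq CM(x)$. The first estimate of the theorem now follows from (\ref{M}).

Finally, let $V$ be the segment from $x$ to $x+mz$, contained in $Q_{0}$, and let $h$ be the least power of $2$ with $h\geq m|z|$. By (\ref{sel}),
\[
|\Delta_{z}^{m}f(x)|\leq2^{m}\Bigl(\max_{i}e(f_{i};x,h)+\cD(u;x,h)\Bigr).
\]
The second estimate follows from (\ref{em}) and Proposition~\ref{prop:defect}.\qed

\subsection{Proof of Theorem~\ref{thm:roots}}

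By a classical theorem of Ostrowski (see~\cite[Section~1.3]{RS}), if $|a|\leq A$ and $|\tilde a|\leq A$, the roots of the two corresponding polynomials can be matched within distance $C(d,A)|a-\tilde a|^{1/d}$. Let $F_{1}\leq\ldots\leq F_{d}$ be the real parts of the roots, and let $F_{d+1}\leq\ldots\leq F_{2d}$ be their imaginary parts. These are semialgebraic and $(1/d)$-H\"older functions on $X=\{|a|\leq A\}$. The real and imaginary parts of a continuous root satisfy the assumptions of Theorem~\ref{thm:tame}. This proves the two estimates for $\lambda$.

It remains to consider $\Lambda$. Let $x\in Q\subseteq Q_{0}$, and let $h$ and the classes be as in the previous proof, with $V=Q$ and $u=a$. For each ordered pair of classes, count the roots at $y\in Q$ whose real part is a value $f_{i}(y)$ from the first class, and whose imaginary part is a value $f_{j}(y)$ from the second one. The roots depend continuously on $y$, and different classes never share a value. So this number is locally constant, hence constant in $Q$.

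In view of (\ref{class}), there are indices $i_{\nu}$ and $j_{\nu}$, independent of $y$, such that at every $y\in Q$ the roots can be numbered with
\[
\bigl|\lambda_{\nu}(y)-f_{i_{\nu}}(y)-\sqrt{-1}\,f_{j_{\nu}}(y)\bigr|\leq2\cD(a;x,h),\qquad\nu=1,\ldots,d.
\]
Together with (\ref{er}) this gives $\cN_{r}\Lambda(x)\leq CM(x)$, and we conclude by (\ref{M}).\qed

\subsection{Proofs of the corollaries}

\subsubsection*{Proof of Corollary~\ref{cor:scales}}

For $q\leq p$, statement (1) follows from H\"older's inequality. By (\ref{sel}) and (\ref{crude}), the root $\lambda$ is $(1/d)$-H\"older continuous. This settles the case $q=\infty$, and for $p<q<\infty$ it gives
\[
\|\Delta_{z}^{m}\lambda\|_{L^{q}}^{q}\leq C|z|^{(q-p)/d}\,|z|^{rp}=C|z|^{q/d+1}.
\]

For (2), we take $M=C\ep^{-1/p}$, and a compact set $Y\subseteq\{\cN_{r}\lambda\leq M\}$ with $|Q_{0}\setminus Y|\leq\ep$. By (\ref{taylor}), the polynomials $q_{x}$ with $x\in Y$ have coefficients bounded by $CM$. For $x,y\in Y$, they satisfy $|q_{x}-q_{y}|\leq CM|x-y|^{r}$ in a cube of side $|x-y|$ containing both points. Hence
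\[
|\partial^{\gamma}(q_{x}-q_{y})(x)|\leq CM|x-y|^{r-|\gamma|}\qquad\text{for }|\gamma|<r.
\]
Whitney's extension theorem~\cite[Chapter~VI]{stein} provides a function of class $C^{r}$, with norm at most $CM$, which agrees with $\lambda$ in $Y$.

If $r=j$ is an integer, the derivatives of order $j$ of this function are bounded by $C\ep^{-1/p}$, and almost everywhere in $Y$ they are the approximate derivatives of $\lambda$. This is the weak $L^{p}$ bound of statement (3). For $j=1$ we have $p>1$ and $|\lambda(y)-\lambda(x)|\leq C\cN_{1}\lambda(x)|y-x|$. The difference quotients are thus dominated by a function in $L^{q}$ for some $q>1$. So $\lambda$ is a Sobolev function, and $|\nabla\lambda|\leq C\cN_{1}\lambda$.

For (4) we observe that $1/r<p$, so that $(\cN_{r}\lambda)^{1/r}$ is integrable, and that
\[
E_{r}(\lambda,I_{i})^{1/r}\leq\int_{I_{i}}(\cN_{r}\lambda)^{1/r}.
\]
We sum over $i$. When $r\leq1$, the quantity $E_{r}(\lambda,I_{i})$ is comparable with the oscillation of $\lambda$ in $I_{i}$. For the last assertion we divide $[0,1]$ into $\nu$ intervals which carry equal parts of the integral of $1+(\cN_{r}\lambda)^{1/r}$.\qed

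\subsubsection*{Proof of Corollary~\ref{cor:stab}}

Let $\delta:=\|a-\tilde a\|_{L^{\infty}(Q_{0})}$, which we can assume to be positive, and let $\varphi$ be a component of $\Phi(\Lambda)-\Phi(\tilde\Lambda)$. Then $\varphi=F\circ a-F\circ\tilde a$, where $F$ is semialgebraic and $(1/d)$-H\"older. In particular $|\varphi|\leq C\delta^{1/d}$. We apply Theorem~\ref{thm:tame} twice, with smoothness $d$ and with smoothness $s$. As in the previous proof, we get that $\varphi$ is a Sobolev function, and
\begin{equation}\label{two}
\|\nabla\varphi\|_{d/(d-1),w}\leq C,\qquad\|\cN_{r}\varphi\|_{p,w}\leq C.
\end{equation}

Now we use a pointwise interpolation argument, in the spirit of~\cite{MS}. Let $x$ be a point where $M:=\delta^{1/d}+\cN_{r}\varphi(x)$ is finite. Since $r>1$, (\ref{taylor}) shows that $\nabla\varphi(x)=\nabla q_{x}(x)$. In a cube of side $h$ which contains $x$ and is contained in $Q_{0}$, we have $|q_{x}|\leq C(\delta^{1/d}+Mh^{r})$. The choice $h=(\delta^{1/d}/M)^{1/r}\leq1$ gives
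\[
|\nabla\varphi(x)|\leq C\delta^{1/d}h^{-1}=C\delta^{1/d-1/s}M^{1/r}.
\]
Since $pr=s/(s-1)$, it follows that
\[
\|\nabla\varphi\|_{s/(s-1),w}\leq C\delta^{1/d-1/s}.
\]
This proves the result for $q\leq s/(s-1)$. For larger $q$ we write
\[
\frac1q=(1-\tau)\frac{d-1}{d}+\tau\,\frac{s-1}{s},\qquad\tau\in(0,1),
\]
and we interpolate with the first bound in (\ref{two}). We obtain $\|\nabla\varphi\|_{L^{q}}\leq C\delta^{\tau(1/d-1/s)}$, and $\tau(1/d-1/s)=1/d+1/q-1$.\qed

\section{Examples and open problem}\label{sec:ex}

The examples below have $n=1$. Adding dummy variables, one gets examples in every dimension. The first two are adapted from~\cite[Section~4]{GG}.

\begin{ex}\label{ex:p}
Let $P(t,Z)=Z^{d}-t$ and $\lambda(t)=t^{1/d}$. By homogeneity we have $E_{r}(\lambda,[0,t])=c\,t^{1/d}$ with $c>0$. Hence $\cN_{r}\lambda(t)\geq c\,t^{-1/p}$, which is not in $L^{p}$. In the same way, for small $z>0$,
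\[
\|\Delta_{z}^{m}\lambda\|_{L^{q}}\geq c\,z^{1/d+1/q}.
\]
So $p$ is optimal in both estimates of Theorem~\ref{thm:roots}, and so is the value $1/d+1/q$ in Corollary~\ref{cor:scales}.
\end{ex}

\begin{ex}\label{ex:r}
Let $\varphi$ be a nonzero smooth function with compact support in $(0,1)$. For all large $i$ we choose disjoint intervals $I_{i}\subseteq[0,1]$, of length comparable with $i^{-2}$, each divided into intervals of length $2^{-i}$. In each small interval $[t_{0},t_{0}+2^{-i}]$ we set
\[
\lambda(t):=2^{-ir}\varphi(2^{i}(t-t_{0})),
\]
and we set $\lambda:=0$ elsewhere. Since $rd=s$, the function $\lambda^{d}$ is of class $C^{s}$, and $\lambda$ is a continuous root of $Z^{d}-\lambda(t)^{d}$.

For every $r'>r$ we have $\cN_{r'}\lambda\geq c\,2^{i(r'-r)}$ in $I_{i}$. Hence $\cN_{r'}\lambda$ belongs to no weak $L^{q}$ space. For every $m$ and $q$, and a suitable fixed $z_{0}$, we also have
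\[
\|\Delta^{m}_{2^{-i}z_{0}}\lambda\|_{L^{q}}\geq c\,2^{-ir}i^{-2/q}.
\]
Thus the order $s/d$ cannot be increased. Finally, for $q<d/s$ the $q$-variation of $\lambda$ is infinite, because $\sum_{i}2^{i}i^{-2}2^{-irq}=+\infty$.
\end{ex}

\begin{ex}\label{ex:stab}
One component of $\Phi$ is the largest real part of the roots. For the polynomials $Z^{d}-t$ and $Z^{d}-t-\delta$, the difference of these components is $(t+\delta)^{1/d}-t^{1/d}$. The $L^{q}$ norm of its derivative is at least $c\,\delta^{1/d+1/q-1}$.

The polynomials $Z^{d}$ and $Z^{d}-\delta(2+\sin(\delta^{-1/s}t))$ have coefficients which are bounded in $C^{s}$, and at uniform distance at most $3\delta$. In this case the $L^{1}$ norm of the derivative of the difference is at least $c\,\delta^{1/d-1/s}$.

So the exponent in Corollary~\ref{cor:stab} is optimal. For $s=d$, the second pair shows that uniform convergence of the coefficients, together with a bound in $C^{d-1,1}$, does not imply convergence of the roots in $W^{1,1}$.
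\end{ex}

We end with a refinement that our method does not reach. Theorem~\ref{thm:roots} controls a supremum over all scales, while a fractional Sobolev norm is a sum over all scales. For a non-integer $r$, Corollary~\ref{cor:scales} therefore gives $\lambda\in W^{\sigma,q}$, with $1\leq q<p$, only for $\sigma<r$. In Theorem~\ref{thm:tame} this cannot be avoided, as one sees when $F$ is the identity. For roots, Example~\ref{ex:r} does not exclude the limit case.

\paragraph{Open problem}
Let the coefficients of (\ref{pol}) be of class $C^{s}$, where $s/d$ is not an integer, and let $1\leq q<d/(s-1)$. Does every continuous root belong to the Sobolev--Slobodeckij space $W^{s/d,q}$?

\end{document}
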